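\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\St}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Res}{\mathop{\rm Res}}

\begin{document}

\title[Quantized mirror curves and topological recursion]{Quantized mirror curves with arbitrary mass parameters, topological recursion and fermionic spectral traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
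Quantizing the mirror curve of a toric Calabi--Yau threefold produces trace class operators. The coefficients of their Fredholm determinant are conjectured to reproduce, in a 't Hooft limit, the genus expansion of the topological string. We prove this to all orders, up to a normalization independent of the particle numbers. The result holds for every Newton polygon with primitive edges, in any genus and for arbitrary real mass parameters. In particular it covers all local toric del Pezzo surfaces. No explicit kernel for the operators is needed. We attach to the quantized curve a determinantal process with infinitely many particles and show that its correlation functions are of topological type. Following a strategy of Iwaki and Marchal, we first establish a pole property by an independent argument, and then feed it into an induction on the loop equations.
\end{abstract}

\maketitle
\tableofcontents

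\section{Introduction}

The topological recursion of Eynard and Orantin \cite{EO} attaches to a spectral curve a sequence of symplectic invariants $F_g$. For the mirror curve of a toric Calabi--Yau threefold, these are the free energies of the topological string \cite{BKMP,EO2,FLZ}. Their generating series is only formal, and one would like to know a natural function of which it is the asymptotic expansion. Grassi, Hatsuda and Mari\~no \cite{GHM} proposed one. They replace the logarithmic coordinates of the curve by Heisenberg operators with Planck constant $\hbar$, and they conjecture a formula for the Fredholm determinant of the inverse operator. Codesido, Grassi and Mari\~no \cite{CGM} extended this to curves of any genus. The proposal is known as the topological string/spectral theory correspondence.

The Taylor coefficients $Z(N)$ of the determinant are called fermionic spectral traces. As Mari\~no and Zakany observed \cite{MZ}, the correspondence predicts that $\log Z(N)$ is asymptotic to the genus expansion when $N$ and $\hbar$ tend to infinity at a fixed ratio. This prediction is what makes the operator a non-perturbative completion of the string. It has been studied in the following situations:
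\begin{itemize}
\item For operators with three terms, such as the one for local $\PP^2$, Kashaev and Mari\~no \cite{KM} computed the inverse with the quantum dilogarithm. This turns $Z(N)$ into a matrix integral, whose first orders were checked in \cite{MZ}.
\item Similar integrals and checks were obtained for local $\PP^1\times\PP^1$ in \cite{KMZ} and for the resolution of $\C^3/\Z_5$ in \cite{CGM}. Planar limits of the one-cut integrals were computed in \cite{Za}.
\item For local $\PP^2$, Brini \cite{Br} related the free energies near the conifold point, in all genera, to an ensemble of repelling particles on a half-line, and deduced the conifold gap. For the gap in the topological recursion itself, see \cite{FCCZ}.
\end{itemize}
All the spectral results in this list start from an explicit kernel, which is available only for special polygons. We know of none for the Hirzebruch surface $\mathbb F_1$, for instance, and of no proof of the prediction for a general polygon.

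\medskip
In this article we prove the prediction for all polygons with primitive edges. With $T=\hbar/2\pi$, our result reads
\begin{equation}\label{eq:intro}
\log\frac{Z(N)}{Z(N')}\sim\sum_{g\ge0}T^{2-2g}\Big(F_g(N/T)-F_g(N'/T)\Big).
\end{equation}
Here $F_g(\lambda)$ is the symplectic invariant of the Harnack curve whose amoeba has holes of areas $4\pi^2\lambda_v$. Working with ratios removes a factor independent of $N$, which corresponds to the function $A(\xi,\hbar)$ of \cite{GHM,CGM}. We do not compute this factor, and we do not prove the exact formula of \cite{GHM} at finite $\hbar$.

The strategy comes from the work of Iwaki and Marchal on Painlev\'e $2$ \cite{IM}, which concerns the topological type property of \cite{BE,BBE}. There the loop equations determine the first unwanted coefficient of a correlation function only up to a term with a pole. That pole is excluded in advance by the second equation of the Lax pair, and an induction over all correlation functions at once does the rest. In our problem the ambiguous terms have poles at the punctures of the mirror curve, and the loop equations do not detect them. We exclude them with a second description of the system, in the phase space of the Heisenberg operators, where the operator reduces to two terms near each puncture.

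We also rely on other known techniques. Improving a rough bound by loop equations is standard for matrix models \cite{BG,BGK}, and so is the passage to the recursion \cite{BEO}. The use of a maximum principle in Appendix \ref{app:bounds} is inspired by Thoma \cite{Th}. The jump relation in Appendix \ref{app:free} is an analogue of the one for orthogonal polynomials \cite{FIK}.

\section{Summary of the main results}

\begin{itemize}
\item The expansion \eqref{eq:intro} holds uniformly on compact sets of positive 't Hooft parameters (Theorem \ref{thm:main}). It gives the spectral determinant to all orders as a theta series (Corollary \ref{cor:theta}).
\item Every quantized mirror curve in our class defines a Coulomb gas on parallel lines in a strip. Its equilibrium potential is a partial Legendre transform of the Ronkin function (Section \ref{sec:gas}).
\item The correlation functions of this gas are computed by the topological recursion (Theorem \ref{thm:TT}). The gas has infinitely many particles, so the theorems of \cite{BG,BGK} do not apply to it. The pole property (Proposition \ref{prop:pole}) supplies the missing condition at infinity.
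\end{itemize}

\section{Quantized mirror curves}

\subsection{The operator and its spectral traces}
Let $\Delta\subset\R^2$ be a convex lattice polygon. We write $V$ for its set of vertices and $V^\circ$ for its set of interior lattice points, and we put $\g=|V^\circ|$. Throughout we assume that
\begin{equation}\label{eq:assume}
\g\ge1\quad\text{and every lattice point of $\partial\Delta$ is a vertex.}
\end{equation}
Let $\hat x$ be multiplication by $s$ on $L^2(\R,ds)$ and let $\hat p=-i\hbar\partial_s$. Let $\mathcal G$ be the span of the functions $e^{-as^2+bs}$ with $\re a>0$. For $v\in\R^2$ and $\psi\in\mathcal G$ put
\[
q_v(\psi)=\langle\psi,e^{v_1\hat x+v_2\hat p}\psi\rangle=\int_\R e^{v_1s}|\psi(s-i\hbar v_2/2)|^2ds .
\]
We have
\begin{equation}\label{eq:translate}
q_{v+w}(\psi)=q_v\big(e^{(w_1\hat x+w_2\hat p)/2}\psi\big).
\end{equation}
By the spectral theorem, $\log q_v(\psi)$ is therefore convex in $v$.

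Fix real mass parameters $\xi_v$, $v\in V$. The quantized mirror curve is
\[
\mathsf O=\sum_{v\in V}e^{T\xi_v}e^{v_1\hat x+v_2\hat p},\qquad T=\frac{\hbar}{2\pi}.
\]
Let $\mathcal H$ be the completion of $\mathcal G$ for the form of $\mathsf O$. By convexity, each $q_v$ with $v\in V^\circ$ is represented by a bounded positive operator $A_v$ on $\mathcal H$. Formally $A_v=\mathsf O^{-1}e^{v_1\hat x+v_2\hat p}$. These operators are trace class (Appendix \ref{app:bounds}). The spectral determinant and the fermionic spectral traces of \cite{GHM,CGM} are defined by
\begin{equation}
\Xi(\kappa)=\det\Big(1+\sum_{v\in V^\circ}\kappa_vA_v\Big)=\sum_{N\in\Z_{\ge0}^{\g}}Z(N)\kappa^N .
\end{equation}
If $V^\circ=\{0\}$, then $\Xi(\kappa)=\det(1+\kappa\mathsf O^{-1})$ for the Friedrichs extension of $\mathsf O$.

\subsection{Harnack curves}\label{sec:harnack}
Let $P(X,Y)$ be a real Laurent polynomial with Newton polygon $\Delta$, whose coefficient at each vertex $v$ has absolute value $e^{\xi_v}$. Suppose that $P=0$ is a smooth simple Harnack curve \cite{Mi}. Its compactification $\Sigma$ has genus $\g$ and one puncture for each edge. The Ronkin function $R(u,p)$ is the mean of $\log|P|$ on the torus $|X|=e^u$, $|Y|=e^p$. We use the following facts \cite{Mi,MR,PR,KO,KO2,Ol}.
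\begin{enumerate}
\item[(H1)] The complement of the amoeba consists of one non-empty open convex set $\Pi_v$ for each $v\in V\cup V^\circ$, which is bounded exactly when $v\in V^\circ$. The function $R$ is convex and $C^1$. On $\Pi_v$ it equals $\ell_v=v_1u+v_2p+\xi_v$. This defines $\xi_v$ for $v\in V^\circ$.
\item[(H2)] The real locus maps bijectively onto the boundary of the amoeba and cuts $\Sigma$ into two conjugate halves. One half $\Sigma_+$ maps diffeomorphically onto the interior of the amoeba, where $R$ is strictly convex. It carries holomorphic functions $x,y$ with $\re x=\log|X|$, $\re y=\log|Y|$ and $\pi\nabla R=(-\im y,\im x)$.
\item[(H3)] Up to changes of sign of $X$, $Y$ and $P$, these curves are smoothly parametrized by the numbers $\lambda_v=\operatorname{area}(\Pi_v)/4\pi^2$, $v\in V^\circ$, which range over $\R_{>0}^{\g}$.
\end{enumerate}

We now choose coordinates. An area preserving affine map of $\Delta$ does not change $\Xi$, by \eqref{eq:translate} and the metaplectic representation. Adding an affine function $a(v)$ to the $\xi_v$ multiplies $Z(N)$ by $\exp(-T\sum N_va(v))$, and it adds $a(v)$ to the interior $\xi_v$ as well. Pick an integer $f$ such that $v_2-fv_1$ separates the lattice points. Using these invariances, we may write the points as
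\[
v=(\alpha_v,\theta_v/\pi),\qquad\text{with distinct }\theta_v\in[0,\pi],
\]
and assume that the lowest and highest vertices are $(0,0)$ and $(0,1)$, both with $\xi_v=0$. We transform $x,y,u,p$ dually, so that $dx$ is a multiple of $d\log(XY^f)$. The other vertices are called \emph{outer}, and the points of $V^\circ$ are called \emph{inner}. From now on, $v$ is outer or inner unless we say otherwise.

Let $I_v$ be the projection of $\overline{\Pi_v}$ on the $u$-axis. It is a segment for inner $v$ and a half-line for outer $v$. We call $I_v+i\theta_v$ the \emph{slit} of $v$. For fixed $u$, the function $\pi\partial_pR$ increases from $0$ to $\pi$, and it is stationary only on the sets $\overline{\Pi_v}$. By (H2), $z=x$ therefore maps $\Sigma_+$ conformally onto the strip
\[
\St=\{0<\im z<\pi\}
\]
minus the slits. We always write $u=\re z$ and $\jb u=1+|u|$.

By reflection, an open dense subset of $\Sigma$ is identified with the cylinder $\C/2\pi i\Z$ cut along the slits and their complex conjugates. The function $y$ is single-valued there. One recovers $\Sigma$ by gluing each side of a slit to its conjugate. We write $\Omega_\delta$ for the set of points of the cylinder at distance at least $\delta$ from all the cuts.

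The slits have $2\g+|V|-2$ tips, which is the number of zeros of $dx$. So the tips are the branch points, they are simple, and $dy\neq0$ there. Near the slit of $v$ the local involution is $\sigma z=z-2i\theta_v$. We put
\[
[F](z)=F(z)-F(\sigma z).
\]
Each horizontal channel between consecutive half-infinite slits (or between such a slit and $\partial\St$), together with its conjugate, is a neighbourhood of a puncture. If its width is $d$, a local coordinate is $e^{\mp\pi z/d}$.

\subsection{Spectral curve and topological recursion}
We take the $\g$ compact ovals as $\mathcal A$-cycles. This marking is the maximal conifold frame of \cite{CGM}. The cycle $\mathcal B_v$ runs in the cut cylinder from the conjugate of the slit of $v$ to the slit. Let $\omega_{0,2}=B$ be the Bergman kernel normalized on the $\mathcal A$-cycles, and let $\omega_{0,1}=y\,dx/2\pi i$. The Eynard--Orantin differentials are defined by
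\begin{multline*}
\omega_{g,n+1}(z_0,L)=\sum_{\text{tips}}\Res_{z}\frac{\int_{\sigma z}^zB(z_0,\cdot)}{2(\omega_{0,1}(z)-\omega_{0,1}(\sigma z))}\\
\times\Big(\omega_{g-1,n+2}(z,\sigma z,L)+\sum{}'\,\omega_{g_1,1+|I|}(z,I)\,\omega_{g_2,1+|I'|}(\sigma z,I')\Big).
\end{multline*}
The sum is over $g_1+g_2=g$ and $I\sqcup I'=L$, omitting the terms that contain $\omega_{0,1}$. In the denominator, $y$ is continued analytically through the tip. For $g\ge2$ put $F_g=(2-2g)^{-1}\sum\Res\big(\int^z\omega_{0,1}\big)\omega_{g,1}(z)$.

We recall three properties \cite{EO,BEO}. First, for $2g-2+n>0$ the $\omega_{g,n}$ are symmetric, have poles only at the tips, and have no $\mathcal A$-periods. Second, they satisfy the linear and quadratic loop equations. These say that $\omega_{g,n+1}(z,L)+\omega_{g,n+1}(\sigma z,L)$ divided by $dx$, and the bracket above with the omitted terms restored divided by $dx^2$, are regular at the tips. Third, with $\omega_{g,0}=F_g$ and $x$ fixed,
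\begin{equation}\label{eq:variation}
\partial_{\lambda_v}\omega_{g,n}=\oint_{\mathcal B_v}\omega_{g,n+1}\qquad\text{for }(g,n)\ne(0,0).
\end{equation}
This determines $F_1$ up to a constant. The prepotential is given by $\partial_{\lambda_v}F_0=-\xi_v(\lambda)$. Its Hessian is the negative definite matrix $\re\oint\oint B$. The $\mathcal B$-periods of the stable differentials are real, because the curve is real.

We identify differentials with functions by dividing by $dx$ in each variable. On $\Omega_\delta$, the stable $\omega_{g,n}$ then decay exponentially in each $|u_i|$. Away from the diagonal, $|B(z,z')|\le Ce^{-c|u-u'|}$.

\subsection{Spectral traces and symplectic invariants}

\begin{thm}\label{thm:main}
Assume \eqref{eq:assume}. Let $\mathcal K\subset\R_{>0}^{\g}$ be compact and let $g_0\ge0$. As $T=\hbar/2\pi\to\infty$,
\[
\log\frac{Z(N)}{Z(N')}=\sum_{g=0}^{g_0}T^{2-2g}\Big(F_g(N/T)-F_g(N'/T)\Big)+O(T^{-2g_0}),
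\]
uniformly for integer vectors $N,N'\in T\mathcal K$.
\end{thm}

\begin{cor}\label{cor:theta}
Let $\lambda=N/T\in\mathcal K$, and let $\kappa\in\C^{\g}$ satisfy $|\kappa_v|=e^{T\xi_v(\lambda)}$. Then
\[
\frac{\Xi(\kappa)}{Z(N)\kappa^N}=\sum_{\substack{k\in\Z^{\g}\\|k|\le\sqrt T}}\kappa^k\exp\sum_{g=0}^{g_0}T^{2-2g}\big(F_g(\lambda+k/T)-F_g(\lambda)\big)+O(T^{-2g_0}).
\]
\end{cor}

The right-hand side is the non-perturbative partition function of Eynard and Mari\~no \cite{EM}. Both statements are proved in Appendix \ref{app:free}, using Sections \ref{sec:gas} and \ref{sec:TT}.

\begin{rem}
For local $\PP^2$ and $\lambda\to0$, the number $\xi_0$ tends to the Mahler measure of $X+Y+(XY)^{-1}-3$. This equals $3\im\operatorname{Li}_2(e^{i\pi/3})/\pi$, in agreement with the term linear in $N$ found in \cite{MZ}.
\end{rem}

\section{The Coulomb gas of a quantized mirror curve}\label{sec:gas}

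From now on $T$ is large. Constants $c,C>0$ are independent of $T$ and locally uniform in $\lambda$, unless we say otherwise.

\subsection{A determinantal process}
For $\psi\in\mathcal G$ put $f(z)=\sqrt T\,\overline{\psi(T\bar z)}$. Then
\[
q_v(\psi)=\int e^{T\alpha_vu}|f(u+i\theta_v)|^2du .
\]
The two extreme vertices give the norm of the Hardy space $H^2(\St)$, whose reproducing kernel is
\[
S(z,z')=\frac{i}{4\pi\sinh((z-\bar z')/2)} .
\]
The space $\mathcal H$ consists of all $f\in H^2(\St)$ for which the $q_v$ are finite. Indeed, such an $f$ is approximated by multiplying it by $e^{-\epsilon z^2}$ and then convolving with a narrow Gaussian, and the result is a norm convergent integral of elements of $\mathcal G$.

Fix $\lambda$, and put $\kappa_v=e^{T\xi_v(\lambda)}$ for inner $v$. Let $\phi_v(u)=\alpha_vu+\xi_v$. Let $h$ be a bounded real function on the lines $\R+i\theta_v$, and let $\nu$ be the measure equal to $e^{T\phi_v+h}du$ on the line of $v$. We give $\mathcal H$ the equivalent norm
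\[
\|f\|_\nu^2=\|f\|^2_{H^2}+\int|f|^2d\nu ,
\]
and we denote its reproducing kernel by $K$. This kernel is a locally trace class positive contraction on $L^2(\nu)$, so it defines a determinantal process $\PP_\nu$ \cite{So}. We write $\mathsf X=\{z_a\}$ for its particles and $\mathbf N_v$ for the number of particles on an inner line.

Suppose that $h'$ is bounded and $\int|h'|K(z,z)d\nu<\infty$. Then $\E_\nu\exp\sum h'(z_a)$ is the determinant of the form $\|\cdot\|^2_{e^{h'}\nu}$ relative to $\|\cdot\|_\nu^2$. Relative determinants are multiplicative, so tilting $\PP_\nu$ by $\exp\sum h'(z_a)$ gives $\PP_{e^{h'}\nu}$. In particular the law conditioned on $\mathbf N$ does not depend on $\kappa$, and
\begin{equation}\label{eq:count}
\PP_\nu(\mathbf N=N)=Z(N)\kappa^N/\Xi(\kappa)\qquad\text{if }h=0 .
\end{equation}
We define the potential and the resolvent of the gas by
\[
b(z,s)=\frac{\sinh((z-s)/2)}{\sinh((z-\bar s)/2)},\qquad U(z)=-\sum_a\log|b(z,z_a)|^2,\qquad W=-\partial_zU .
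\]
The function $-\log|b|^2$ is the Green function of $\St$. It decays exponentially, and $W$ is meromorphic on the cylinder.

\begin{lem}\label{lem:GNZ}
We have $K(z,z)=S(z,z)\,\E_\nu e^{-U(z)}$. For every measurable $F\ge0$,
\begin{equation}\label{eq:GNZ}
\E_\nu\sum_aF(z_a,\mathsf X\setminus z_a)=\int\E_\nu\big[F(s,\mathsf X)e^{-U(s)}\big]S(s,s)\,d\nu(s).
\end{equation}
\end{lem}

\begin{proof}
First restrict $\nu$ to $|u|\le r$. The process then has density proportional to $\det S(z_a,z_{a'})$. By Cauchy's determinant formula, adding a particle at $z$ multiplies this density by $S(z,z)e^{-U(z)}$. Differentiating the partition function with respect to a point mass at $z$ gives the first identity.

As $r\to\infty$ the kernels converge locally uniformly to $K$, by monotone convergence of forms, so the processes converge. Their intensities are $O(T^2\jb u^2)$ uniformly in $r$, by the deterministic bound \eqref{eq:nik}. Distant particles therefore contribute uniformly little to $U(z)$, and the identity passes to the limit.

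Applying it to $e^{h'}\nu$ gives \eqref{eq:GNZ} when $F$ is a function of $s$ times $\exp\sum h'(z_a)$, with $h'$ of compact support. Such functions determine both sides.
\end{proof}

\subsection{The equilibrium potential}
On the closed strip define
\[
H(u+i\theta)=\inf_p\big(R(u,p)-\theta p/\pi\big).
\]
By (H1) and (H2), $H$ is convex in $u$, concave in $\theta$, zero on $\partial\St$, and satisfies $|\nabla H|\le C\jb u$. Moreover,
\begin{equation}\label{eq:obstacle}
H(u+i\theta_v)\ge\phi_v(u),\quad\text{with equality exactly for }u\in I_v .
\end{equation}
Off the slits we have $-\partial_zH=\omega_{0,1}$, so $H$ is harmonic there. Across a slit, $\partial_\theta H$ decreases by $4\pi\mu_v(u)$, where $4\pi^2\mu_v(u)$ is the length of the vertical section of $\Pi_v$. Hence $H$ is the potential of the measure $\sum\mu_v\,du$, and $\int\mu_v\,du=\lambda_v$ for inner $v$. We put
\[
D=U-TH,\qquad J=W-T\omega_{0,1}=-\partial_zD,\qquad \mathcal Y_v=[\omega_{0,1}]+\alpha_v .
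\]
The function $\mathcal Y_v$ is the denominator of the recursion kernel, up to a factor $2$. Its boundary values on the slit are $\mp2\pi i\mu_v$. So near the slit it vanishes only at the tips, and it does so simply on $\Sigma$. For outer $v$ the two edges at $v$ are not parallel, whence
\begin{equation}\label{eq:Y}
|\mathcal Y_v|\asymp\jb u\quad\text{and}\quad\mathcal Y_v'=O(1)\quad\text{at infinity along the slit.}
\end{equation}

\subsection{A priori bounds}
Fix a small $\delta_0>0$. Choose closed intervals $I_v'$ lying between the $\delta_0/2$- and $\delta_0$-neighbourhoods of $I_v$. Let $\mathsf C$ be the event that all particles lie on the sets $I'_v+i\theta_v$. Let $d(z)$ be the minimum of $1$ and the distance from $z$ to these sets.

\begin{prop}\label{prop:bounds}
\emph{(a)} We have $\PP_\nu(\mathsf C)=1-O(e^{-cT})$. For $z\in\St$,
\[
\E_\nu e^{-D(z)}\le(T\jb u)^C,\qquad \E_\nu\big[\mathbf 1_{\mathsf C}\,e^{D(z)/2}\big]\le(T\jb u)^C/d(z).
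\]
For $\delta>\delta_0$ and $z\in\Omega_\delta$, we have $\E_\nu[\mathbf 1_{\mathsf C}|J(z)|^k]\le C_{k,\delta}\log^k(T\jb u)$.

\emph{(b)} Suppose that $N=T\lambda$ is an integer vector. One can multiply the $\kappa_v$ by factors $T^{O(1)}$ so that \emph{(a)} still holds and $\PP_\nu(\mathbf N=N)\ge cT^{-\g/2}$. Consequently the bounds in \emph{(a)} also hold under $\PP_\nu(\,\cdot\mid\mathsf C,\mathbf N=N)$.
\end{prop}

The proof is in Appendix \ref{app:bounds}.

\section{Correlation functions and topological type property}\label{sec:TT}

\subsection{Correlation functions}
Let $N=T\lambda$ be an integer vector. Fix $\delta_1>\delta_0$, small enough that the $\delta_1$-neighbourhoods of the slits are disjoint, lie in $\St$, and contain no further zero of $\mathcal Y_v$.

We need to allow a source. Let $\gamma$ be a compact path in $\Omega_{\delta_1}$, let $a\in\C$, and let $\mathsf c$ be the chain $a\gamma-\bar a\bar\gamma$. Since $\overline{W(z)}=-W(\bar z)$, the integral $\int_{\mathsf c}W$ is real. On $\mathsf C$ it equals $\sum h(z_a)$ for a bounded, exponentially decaying $h$, which we extend by zero. Let $\mathbf P_{\mathsf c}$ be the corresponding law $\PP_\nu$ conditioned on $\mathsf C$ and on $\mathbf N=N$. Put
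\[
B_0(z,z')=\frac1{4\sinh^2((z-z')/2)} .
\]
The correlation function $W_n(z_1,\dots,z_n)$ is the joint cumulant of $W(z_1),\dots,W(z_n)$ under $\mathbf P_{\mathsf c}$, to which we add $\int_{\mathsf c}B_0(z_1,\cdot)$ if $n=1$ and $B_0(z_1,z_2)$ if $n=2$. For an integer $m\ge1$ we compare it with
\[
M_n=\sum_{\substack{g,k\ge0\\2g-2+n+k\le m}}\frac{T^{2-2g-n-k}}{k!}\int_{\mathsf c}\!\cdots\!\int_{\mathsf c}\omega_{g,n+k},
\]
where the last $k$ variables are integrated. The difference $E_n=W_n-M_n$ is symmetric and holomorphic on $\Omega_\delta^n$ for each $\delta>\delta_0$.

\subsection{Topological type property}

\begin{thm}\label{thm:TT}
For all $n,m\ge1$ and $\delta>\delta_0$, we have $E_n=O(T^{-m})$. The bound is uniform on compact subsets of $\Omega_\delta^n$ and for bounded $a$.
\end{thm}

For $\mathsf c=0$ this says that $W_n\sim\sum_gT^{2-2g-n}\omega_{g,n}$. The proof rests on the following statement, in which $T$ is fixed. Appendix \ref{app:pole} proves it without any use of the loop equations.

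\begin{prop}[Pole property]\label{prop:pole}
Let $h=0$, and let $\theta\in(0,\pi)$ differ from all the $\theta_v$. For each sign $\pm$ there are probability densities $\chi_k$ on $\R$, with all moments finite and with mass escaping to $\pm\infty$, such that
\[
\int\chi_k(u)J(u+i\theta)\,du\longrightarrow0\quad\text{in }L^2(\PP_\nu).
\]
\end{prop}

The density of $\mathbf P_{\mathsf c}$ with respect to this law has finite moments of all orders, and so do the $J(z_i)$ under $\mathbf P_{\mathsf c}$. Also $M_n-\delta_{n,1}T\omega_{0,1}$ decays in $u_1$. By H\"older's inequality,
\begin{equation}\label{eq:avg}
\int\chi_k(u)E_n(u+i\theta,z_2,\dots,z_n)\,du\longrightarrow0
\end{equation}
along a horizontal line in each channel. A differential with a simple pole at a puncture tends to a non-zero constant in that channel. So \eqref{eq:avg} is the form in which we know that there are no such poles.

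\subsection{Loop equations}
We write $F\prec T^{-\beta}$ if, for all $\epsilon>0$ and all $\delta\in(\delta_0,\delta_1)$, we have $|F|\le C_{\epsilon,\delta}T^{-\beta+\epsilon}\prod_i\jb{u_i}^\epsilon$ on $\Omega_\delta$. Proposition \ref{prop:bounds} gives $E_n\prec1$.

Let $\delta_0<\delta<\delta'<\delta_1$. The \emph{tube} of $v$ is the $\delta$-neighbourhood of its slit, and $\Gamma_v$ is the positively oriented boundary of the tube. A function near $\Gamma_v$ is called \emph{regular} if it extends holomorphically to the tube with polynomial growth. For $L=(z_2,\dots,z_n)\in\Omega_{\delta'}^{n-1}$ put
\[
Q_n(z,L)=[[W_{n+1}]](z,z,L)+\sum_{I\sqcup I'=L}[W_{1+|I|}](z,I)\,[W_{1+|I'|}](z,I').
\]
The double bracket acts on the first two variables, and $B_0$ is removed from $W_2$ in that term. In the sum, $[W_1]$ stands for $[W_1]+T\alpha_v$.

\begin{prop}\label{prop:loop}
The function $E_n(z,L)+E_n(\sigma z,L)$ is regular, and $\oint_{\Gamma_v}E_n\,dz=0$ for inner $v$. The function $Q_n$ is regular up to an error which is $e^{-c|u|}$ times a quantity $\prec T^{-m}$. The same is true of $Q_n$ with $M$ in place of $W$.
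\end{prop}

\begin{proof}
The poles of $W(z)$ and $W(\sigma z)$ in the tube cancel in their sum. For inner $v$ we have $\oint_{\Gamma_v}J\,dz=2\pi i(N_v-T\lambda_v)=0$. Together with the properties of the $\omega_{g,n}$, this gives the first sentence.

Let $\Phi=\exp\sum_{i\ge2}t_iJ(z_i)$ with formal variables $t_i$, and put
\[
\mathcal W(z)=[W](z)+T\alpha_v+\int_{\mathsf c}[B_0](z,\cdot)+\sum_it_i[B_0](z,z_i).
\]
Near a particle $z_a$ of the line of $v$, direct computation gives
\[
\mathcal W(z)=\frac2{z-z_a}+r_a+O(z-z_a).
\]
Here $r_a$ is the horizontal logarithmic derivative, with respect to $z_a$, of $\Phi$ times the weight $e^{T\phi_v+h-U}S$ of that particle in \eqref{eq:GNZ}. With $k(z)=1/(2\sinh(z/2))$, the random function
\[
\Phi\Big(\mathcal W(z)^2-4\sum_a(\partial_{z_a}+r_a)\,k(z-z_a)\Big)
\]
is therefore holomorphic in the tube. It equals its Cauchy integral over $\Gamma_v$ with kernel $k$, so its expectation is regular.

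By \eqref{eq:GNZ}, the expectation of the term with $\sum_a$ is the integral of a total derivative over $I'_v$. Only the finite endpoints $s$ of $I'_v+i\theta_v$ contribute. We bound them with the $\kappa$ of Proposition \ref{prop:bounds}(b). At such an endpoint $H-\phi_v\ge c$, so $e^{T\phi_v}\E_\nu e^{-U(s)}=O(e^{-cT})$. Since $0\le e^{-U}\le1$, H\"older's inequality with exponent close to $1$ absorbs the monomials in $J(z_i)$ coming from $\Phi$. The factor $k(z-s)$ provides the decay in $u$. Dividing by the expectation of $\Phi$ and extracting the coefficient of $t_2\cdots t_n$ gives the claim for $Q_n$.

Now replace $W$ by $M$. The coefficient of each power $T^j$ with $j>-m$ is invariant under $\sigma$, so it is single-valued in the tube. It has no pole at the tips, by the linear and quadratic loop equations of the recursion, integrated over $\mathsf c$ in the extra variables. Each remaining term is $O(T^{-m})$, has no factor $\mathcal Y_v$, and contains a stable differential evaluated at $z$ or $\sigma z$. It therefore decays exponentially.
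\end{proof}

\subsection{Solving the linearized equation}
For outer $v$ and a function $F$ on $\Gamma_v$, let $F^\pm(u)$ denote its values on the upper and lower sides, for $u\in I_v$.

\begin{lem}\label{lem:inverse}
Let $0<\epsilon<1/2$. Let $E$ be holomorphic on $\Omega_\delta$, and let $G_v$ be holomorphic in a uniform neighbourhood of $\Gamma_v$. Assume that $|E|\le A'\jb u^\epsilon$ and $|G_v|\le A\jb u^\epsilon$. Assume also that $E+E\circ\sigma$ and $\mathcal Y_v[E]+G_v$ are regular for all $v$, and that $\oint_{\Gamma_v}E\,dz=0$ for inner $v$.

\emph{(a)} On the contours at distance $\delta'$ from the outer slits,
\[
\big|[E]^++[E]^-\big|\le C(A+A')\jb u^{\epsilon-1}.
\]

\emph{(b)} Suppose moreover that $E$ satisfies \eqref{eq:avg}, and that $\int|G_v^+-G_v^-|\jb u^{-1}du\le A$ for all outer $v$. Then $|E|\le CA$ on $\Omega_{\delta'}$.
\end{lem}

\begin{proof}
Let $\mathcal N_v\subset\Sigma$ be the double cover of the tube. It is bounded by $\Gamma_v$ and $\sigma\Gamma_v$. Put $\Theta(z_0,z)=\int_{\sigma z}^zB(z_0,\cdot)$, the path being taken in $\mathcal N_v$. This is well defined, because $B$ has no $\mathcal A$-periods, and it is bounded for $z_0\in\Omega_{\delta'}$. Consider
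\begin{equation}\label{eq:particular}
\tilde E(z_0)=-\frac1{4\pi i}\sum_v\int_{\Gamma_v}\Theta(z_0,z)\,\frac{G_v(z)}{\mathcal Y_v(z)}\,dz .
\end{equation}
On the two sides of an outer slit, $\Theta$ converges to differentials $\Theta^\pm_\infty(z_0)$ with simple poles at the two adjacent punctures. For part (a) we subtract $\Theta_\infty^\pm$ from $\Theta$ on these sides, which makes the integral converge.

By the Plemelj formula, $\tilde E$ equals $-G_v/2\mathcal Y_v$ near $\Gamma_v$, and the opposite at the corresponding point of $\sigma\Gamma_v$, up to one holomorphic differential on $\mathcal N_v$. By hypothesis the same is true of $E$. Here we use that $dx/\mathcal Y_v$ is holomorphic at the tips. So $\varpi=E-\tilde E$ extends holomorphically to $\Sigma$ minus the punctures. It grows at most polynomially in $u$, so its poles there are at most simple. It has no $\mathcal A$-periods. Such differentials form a finite dimensional space, and evaluation on a fixed compact set shows that $\varpi$ has norm at most $C(A+A')$.

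Let $\mathcal PF=[F]^++[F]^-$ at distance $\delta'$ from an outer slit. The upper point and the $\sigma$-image of the lower point approach the same puncture, and conversely. So $\mathcal PF=O(e^{-c|u|})$ for a differential $F$ with simple poles at the punctures. This applies to $\varpi$ and to $\Theta_\infty^\pm$. The bound on $B$ gives
\[
|\Theta|\le Ce^{-c(|u_0|-|u|)}\ \text{ for }|u|\le|u_0|,\qquad|\Theta-\Theta_\infty^\pm|\le Ce^{-c(|u|-|u_0|)}\ \text{ for }|u|\ge|u_0| .
\]
Hence $\mathcal P$, acting on $z_0$, sends the subtracted kernel to $O(e^{-c||u|-|u_0||})$. With \eqref{eq:Y} this proves (a).

For (b) we make no subtraction, and we integrate over the two sides of each outer slit together. The function $\Theta/\mathcal Y_v$ is even under $\sigma$, so it is holomorphic in the tube. It is $O(\jb u^{-1})$. Its derivative, and hence the difference of its values on the two sides, is
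\[
O\big(\jb u^{-2}+\jb u^{-1}e^{-c|u-u_0|}\big).
\]
With the hypothesis on $G_v^+-G_v^-$, this shows that \eqref{eq:particular} converges and that $|\tilde E|\le CA$. For fixed $z$ we have $\Theta(z_0,z)\to0$ as $|u_0|\to\infty$, so $\tilde E(z_0)\to0$ by dominated convergence.

The new $\tilde E$ differs from the previous one by a combination of the $\Theta^\pm_\infty$. So $E-\tilde E$ is again a differential with at most simple poles at the punctures and no $\mathcal A$-periods. By \eqref{eq:avg} all its residues vanish. It is therefore zero.
\end{proof}

\subsection{Proof of the expansion using loop equations}
We prove by induction on $\beta=0,1,\dots,m+1$ the statement
\[
\mathcal S_\beta:\qquad E_n\prec T^{-\beta}\quad\text{for all }n\ge1 .
\]
We already know $\mathcal S_0$, and $\mathcal S_{m+1}$ implies Theorem \ref{thm:TT}. Assume $\mathcal S_\beta$ for some $\beta\le m$. Put $M_n'=M_n-\delta_{n,1}T\omega_{0,1}$. Subtracting the two quadratic equations of Proposition \ref{prop:loop}, we find that $\mathcal Y_v[E_n]+G_v$ is regular, where
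\[
2T\,G_v=[[E_{n+1}]](z,z,L)+\sum_{I\sqcup I'=L}[E_{1+|I|}](z,I)\,\big[E_{1+|I'|}+2M'_{1+|I'|}\big](z,I')+\text{errors}.
\]
The errors are those of Proposition \ref{prop:loop}. On $\Gamma_v$ the functions $M'_k$ are bounded and integrable, uniformly for $L\in\Omega_{\delta'}^{n-1}$. Hence $G_v\prec T^{-\beta-1}$.

Lemma \ref{lem:inverse}(a) now gives, for all $n$ and all contours,
\begin{equation}\label{eq:Pdecay}
\jb{u_1}\big([E_n]^++[E_n]^-\big)\prec T^{-\beta}.
\end{equation}
By symmetry, the same holds in each variable. We use this to estimate $G_v^+-G_v^-$. For a function $F$ of two points of $\Gamma_v$ we have
\[
F^{++}-F^{--}=(F^{++}+F^{-+})-(F^{-+}+F^{--}).
\]
So by \eqref{eq:Pdecay}, the term $[[E_{n+1}]]$ and the products $[E][E]$ contribute to $2T(G_v^+-G_v^-)$ a quantity which is $\jb u^{-1}$ times something $\prec T^{-\beta}$. The terms containing $M'$ and the errors decay exponentially away from $0$ and from the $u_i$. Altogether,
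\[
\int|G_v^+-G_v^-|\jb u^{-1}du\prec T^{-\beta-1}.
\]
The pole property \eqref{eq:avg} allows us to apply Lemma \ref{lem:inverse}(b), which gives $E_n\prec T^{-\beta-1}$. Since $\delta'>\delta_0$ is arbitrary, $\mathcal S_{\beta+1}$ holds. This proves Theorem \ref{thm:TT}. \qed

\begin{rem}
The pole property cannot be dropped. Multiplying the coefficient of an outer vertex by a constant changes its weight by a constant, which leaves the loop equations unchanged. It changes $W_1$ at order $T^0$ by a differential with poles at the two adjacent punctures.
\end{rem}

\section{Outlooks}

Several questions remain open.
\begin{itemize}
\item The factor independent of $N$ is not determined here. Computing it would require estimates that are uniform as $\lambda\to0$, so that one can reach $Z(0)=1$.
\item If an edge of $\Delta$ is not primitive, some half-infinite slits carry a bounded density. The growth \eqref{eq:Y} then fails, and Lemma \ref{lem:inverse} needs a replacement.
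\item The exact formula of \cite{GHM,CGM} contains terms that are exponentially small in $T$, given by the Nekrasov--Shatashvili free energy. Our estimates do not see them. The process $\PP_\nu$ exists at finite $\hbar$, and it may be a useful starting point for studying them.
\end{itemize}

\appendix

\section{Proof of the a priori bounds}\label{app:bounds}

We prove Proposition \ref{prop:bounds}. Put $\Lambda=T\jb u$.

\subsection{Bounds on the kernel}
Let $\|f\|_\nu\le1$ and $F(u)=e^{T\phi_v(u)/2}f(u+i\theta_v)$. The Hardy norm bounds $f$, so $|F|\le e^{C\Lambda}$ on a disc of fixed radius around $u$. On the disc of half the radius, a Taylor polynomial of degree $O(\Lambda)$ approximates $F$ and $F'$ within $1$. This polynomial has $L^2$ norm $O(1)$ on a real interval of fixed length ending at $u$. The inequalities of Nikolskii and Markov give
\begin{equation}\label{eq:nik}
|F(u)|\le C\Lambda,\qquad|F'(u)|\le C\Lambda^3 .
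\end{equation}
The same argument applies when $\nu$ is restricted to $|u|\le r$.

The function $\log|f|^2+TH$ is subharmonic off the slits. On the slits it is at most $\log(C\Lambda^2)$, by \eqref{eq:obstacle} and \eqref{eq:nik}. The same bound holds at distance $1/\Lambda$ from $\partial\St$, where $TH=O(1)$ and $|f|^2\le S(z,z)\le C\Lambda$. We compare with the harmonic function $2\log|T(z+i)|$ by the Phragm\'en--Lindel\"of principle and take the supremum over $f$. This gives
\[
K(z,z)\le C\Lambda^2e^{-TH(z)}
\]
at distance at least $1/\Lambda$ from $\partial\St$. By Lemma \ref{lem:GNZ} and $S(z,z)\ge1/4\pi$, we get $\E_\nu e^{-D}\le C\Lambda^2$. Closer to the boundary this is trivial, since $U\ge0$.

The intensity of the particles on the line of $v$ therefore satisfies
\begin{equation}\label{eq:intensity}
\rho_v(u)\le C\Lambda^2\exp\big(-T(H(u+i\theta_v)-\phi_v(u))\big).
\end{equation}
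The function $H-\phi_v$ is convex and positive outside $I_v$, so it grows at least linearly there. This gives $\PP_\nu(\mathsf C)=1-O(e^{-cT})$. It also gives $\int\rho_v<\infty$ for inner $v$. Since $\|\cdot\|_\nu$ is equivalent to the norm of $\mathcal H$, the operator $A_v$ is trace class.

\subsection{Upper bound on the potential}
Let $D_a$ be the value at $z_a$ of the function $D$ computed without the particle $z_a$. By \eqref{eq:GNZ} and \eqref{eq:obstacle},
\[
\E_\nu\sum_a\jb{u_a}^{-2}e^{D_a}\le C .
\]
Put
\[
d_a=T\jb{u_a}+\sum_{a'\ne a}\frac{e^{-|u_a-u_{a'}|/2}}{|z_a-z_{a'}|}.
\]
The correlation functions of $\PP_\nu$ are Gram determinants. So \eqref{eq:nik} bounds the two-point function of nearby points $z,z'$ by $\Lambda^C|z-z'|^2$. The three-point function is at most the product of a two-point function and an intensity. Hence $\E_\nu\sum_a\jb{u_a}^{-j}d_a^2\le T^C$ for a large constant $j$. By the Cauchy--Schwarz inequality, the random variable
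\[
\mathcal X=1+\sum_a\jb{u_a}^{-j}d_a\,e^{D_a/2}
\]
satisfies $\E_\nu\mathcal X\le T^C$.

On the disc of radius $c/d_a$ around $z_a$, the function $D$ computed without $z_a$ has gradient $O(d_a)$. So $e^{D(z)/2}\le Ce^{D_a/2}/|z-z_a|$ on this disc. Outside these discs $D$ is subharmonic, it almost surely has polynomial growth, and it vanishes on $\partial\St$. Comparing $D/2$ with $j\log|z+i|$, we obtain
\[
e^{D(z)/2}\le C\,\mathcal X\,\jb u^{j}\big(1+1/\operatorname{dist}(z,\mathsf X)\big)\qquad\text{for all }z\in\St .
\]
This gives the second exponential bound in (a).

The two exponential bounds imply $\E_\nu[\mathbf 1_{\mathsf C}|D(z)|^k]\le C_k\log^k\Lambda$ on $\Omega_\delta$. On $\mathsf C$ the function $D$ is harmonic there, and odd under conjugation. The bound on $J$ follows from the mean value property.

\subsection{Fixing the particle numbers}
On $\mathsf C$ we have $2\pi i(\mathbf N_v-T\lambda_v)=\oint_{\Gamma_v}J\,dz$. By \eqref{eq:intensity}, the moments of $\mathbf N_v$ are polynomially bounded. Hence
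\begin{equation}\label{eq:Nmoments}
\E_\nu|\mathbf N_v-T\lambda_v|^k\le C_k\log^kT .
\end{equation}
Now let $\kappa=e^{T\xi(\lambda')}$ with $\lambda'$ near $\lambda$. The map $\lambda'\mapsto\E_\nu\mathbf N/T$ is continuous and lies within $O(\log T/T)$ of the identity. By Brouwer's theorem there is $\lambda'=\lambda+O(\log T/T)$ with $\E_\nu\mathbf N=N$. The maximum principle and \eqref{eq:obstacle} give
\[
|H_\lambda-H_{\lambda'}|\le\max_v|\xi_v(\lambda)-\xi_v(\lambda')|=O(\log T/T).
\]
So (a) remains true for this $\kappa$.

We use Gurvits' inequality \cite{Gu,GL}. It states that for a real stable polynomial $p$ with non-negative coefficients, the coefficient of $s^N$ is at least
\[
\prod_v\frac{N_v^{N_v}e^{-N_v}}{N_v!}\ \inf_{s>0}\frac{p(s)}{s^N}.
\]
The generating function $\E_\nu s^{\mathbf N}$ is a constant times $\det(1+\sum s_vA_v')$, with non-zero positive trace class operators $A'_v$. It is thus a locally uniform limit of such polynomials. The function $\log\E_\nu s^{\mathbf N-N}$ is strictly convex in $\log s$, and it attains its minimum $0$ at $s=1$ because $\E_\nu\mathbf N=N$. The corresponding functions for the polynomials are convex, so their infima converge to $0$. Stirling's formula now gives $\PP_\nu(\mathbf N=N)\ge cT^{-\g/2}$. This proves (b). \qed

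\section{Proof of the pole property}\label{app:pole}

We prove Proposition \ref{prop:pole}. Here $T$ is fixed, $h=0$, and constants may depend on $T$. Let $\eta$ be a centred real Gaussian of norm $1$ in $L^2(\R)$.

\subsection{The density near a puncture}
We claim that for every $v$,
\begin{equation}\label{eq:far}
\big((\rho_v-T\mu_v)*\eta^2\big)(u)\longrightarrow0\qquad\text{as }|u|\to\infty .
\end{equation}
By \eqref{eq:intensity}, only an outer $v$ and the direction of its slit need to be considered.

The function $\rho_v$ is the diagonal of the operator $\mathsf T=\iota\iota^*$ on $L^2(\R)$, where $\iota f=e^{T\phi_v/2}f(\cdot+i\theta_v)$. Introduce the coherent states $\eta_{u,p}(s)=e^{-iTps/2\pi}\eta(s-u)$ and put $t(u,p)=\langle\eta_{u,p},\mathsf T\eta_{u,p}\rangle$. Plancherel's formula gives
\[
(\rho_v*\eta^2)(u)=\frac T{4\pi^2}\int t(u,p)\,dp .
\]
Transporting the norm $\|\cdot\|_\nu$ by $\iota$ and by the translation that sends $\eta$ to $\eta_{u,p}$, we find
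\begin{equation}\label{eq:var}
t(u,p)=\sup_{\psi\in\mathcal G}\Big(2\re\langle\eta,\psi\rangle-\|\psi\|^2-\sum_{w\ne v}e^{T(\ell_w-\ell_v)(u,p)}\langle\psi,e^{\hat a_w}\psi\rangle\Big).
\end{equation}
The sum runs over all the other lattice points of $\Delta$. The operator
\[
\hat a_w=T(\alpha_w-\alpha_v)s+2i(\theta_w-\theta_v)\partial_s
\]
is self-adjoint, and its distribution in the state $\eta$ is a centred Gaussian. Taking $\psi=\eta$ in \eqref{eq:var}, or keeping a single term of the sum, we get
\begin{equation}\label{eq:dom}
0\le1-t\le C\sum_{w\ne v}e^{T(\ell_w-\ell_v)},\qquad0\le t\le Ce^{-T(\ell_w-\ell_v)}\quad\text{for each }w\ne v .
\end{equation}

For large $|u|$, the set of $p$ at which $\ell_v$ is the largest of the $\ell_w$ is an interval $[p_-(u),p_+(u)]$. At each endpoint $\ell_v=\ell_w$ for one of the two vertices $w$ adjacent to $v$. Let $|u|\to\infty$ with $\tau=T(\ell_w-\ell_v)$ fixed. By \eqref{eq:assume}, the coefficients of all the other terms in \eqref{eq:var} tend to zero. These terms are non-negative and finite on $\mathcal G$, and $\mathcal G$ is a form core for $e^{\hat a_w}$. Therefore
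\[
t(u,p)\longrightarrow t_w(\tau)=\langle\eta,(1+e^{\tau+\hat a_w})^{-1}\eta\rangle .
\]
By symmetry $t_w(\tau)+t_w(-\tau)=1$, so $t_w-\mathbf 1_{\tau<0}$ has integral zero. The bounds \eqref{eq:dom} show that $t$ differs from the indicator function of $[p_-,p_+]$ by $O(e^{-c\operatorname{dist}(p,\{p_\pm\})})$. Dominated convergence gives
\[
\int t(u,p)\,dp=p_+(u)-p_-(u)+o(1).
\]
The tentacles of the amoeba are asymptotic to the lines $\ell_v=\ell_w$. So $4\pi^2\mu_v$ also equals the affine function $p_+-p_-$ up to $o(1)$. This proves \eqref{eq:far}.

\subsection{Averaging}
Let $\chi^0_k(u)=1/(|u|\log k)$ for $k\le\pm u\le k^2$, extended by zero, and put $\chi_k=\chi_k^0*\eta^2$. The random variable $\int\chi_kJ\,du$ equals $\sum_af_k(z_a)-T\int f_k\,d\mu$. On each line, $f_k$ is the convolution of $\chi_k$ with an exponentially decaying function. By \eqref{eq:far}, its expectation tends to zero.

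For a determinantal process with Hermitian kernel, the variance of $\sum f_k(z_a)$ is at most $\sum_v\int|f_k|^2\rho_v$. By \eqref{eq:far} we have $\rho_v*\eta^2\le C\jb u$. Jensen's inequality then bounds the variance by
\[
C\int\chi_k^0(u)^2\jb u\,du=O(1/\log k).
\]
This proves Proposition \ref{prop:pole}. \qed

\section{Spectral traces and symplectic invariants}\label{app:free}

We deduce Theorem \ref{thm:main} from Theorem \ref{thm:TT} by adding one particle at a time. Let $\mathbf E_N$ denote expectation under $\mathbf P_0$ with particle numbers $N$.

\subsection{The wave function}
For $|\im z|<\pi$ define
\[
\Psi_N(z)=\frac1{2\sinh(z/2)}\,\mathbf E_N\prod_a\frac{b(z,z_a)}{b(0,z_a)} .
\]
The product equals $\exp\int_0^zW$. Its modulus is $e^{-U(z)/2}$ for $z\in\St$, and $e^{U(\bar z)/2}$ for $\bar z\in\St$.

For a path $\gamma$ from $0$ to $z$, let $\mathcal E(\gamma)$ be the prime form of $\Sigma$ in the trivialization $dx$. Put
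\[
\mathcal L_\lambda(\gamma)=T\int_\gamma\omega_{0,1}-\log\mathcal E(\gamma)+\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{T^{2-2g-n}}{n!}\int_\gamma\!\cdots\!\int_\gamma\omega_{g,n}.
\]

\begin{lem}\label{lem:wave}
For $\gamma$ in a compact family of paths in $\Omega_{\delta_1}$, with $z$ away from $0$, we have $\Psi_N(z)\sim\exp\mathcal L_{N/T}(\gamma)$ to all orders in $1/T$.
\end{lem}

\begin{proof}
Let $I=\int_\gamma J$, and consider the entire function $F(a,a')=\mathbf E_Ne^{aI+a'\bar I}$. For $\mathsf c=a\gamma-\bar a\bar\gamma$ we have $\int_{\mathsf c}J=aI+\bar a\bar I$. The derivative of $\log F(ta,t\bar a)$ in $t$ is the mean of $\int_{\mathsf c}J$ under $\mathbf P_{t\mathsf c}$. Integrating Theorem \ref{thm:TT} with $n=1$ over $t\in[0,1]$, we obtain
\[
\log F(a,\bar a)\sim\frac12\int_{\mathsf c}\int_{\mathsf c}(B-B_0)+\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{T^{2-2g-n}}{n!}\int_{\mathsf c}\!\cdots\!\int_{\mathsf c}\omega_{g,n}.
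\]
The modulus of $F(a,a')$ is at most a value of $F$ on the real plane $a'=\bar a$. So $F$ is bounded on compact subsets of $\C^2$. By the two-constants theorem, an error $O(T^{-m})$ on the real plane gives an error $O(T^{-cm})$ at $(a,a')=(1,0)$. Since $m$ is arbitrary, the expansion holds there. We conclude with the identity \cite{Fay,ABDKS}
\[
\frac1{\mathcal E(\gamma)}=\frac1{2\sinh(z/2)}\exp\Big(\frac12\int_\gamma\int_\gamma(B-B_0)\Big),
\]
in which the sign of the prime form is chosen accordingly.
\end{proof}

\subsection{Adding a particle}
Fix an inner $v$, and put $N^+=N+e_v$ and $\lambda=N/T$. Choose a small disc $\mathbb D$ centred at a point of the conjugate slit of $v$ which is not a tip. Then choose $\delta_1$ much smaller than its radius. We use the same intervals $I'_w$ for $N$ and $N^+$. Let
\[
r=\frac{Z(N)\,\PP_\nu(\mathsf C\mid\mathbf N=N)}{Z(N^+)\,\PP_\nu(\mathsf C\mid\mathbf N=N^+)}=\frac{Z(N)}{Z(N^+)}\big(1+O(e^{-cT})\big).
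\]

The factor $b(z,s)$ has residue $-2i\sin\theta_v$ at $z=\bar s$, and $S(s,s)=1/(4\pi\sin\theta_v)$. We insert this in \eqref{eq:GNZ} and use \eqref{eq:count}, together with the identity $\overline{b(s,z_a)}\,b(\bar s,z_a)=1$. We find that, up to a holomorphic function on $\mathbb D$,
\[
\Psi_{N^+}(z)=\frac r{2\pi i}\int_{I'_v}\frac{e^{T\alpha_vu'}\,\Psi_N(u'+i\theta_v)}{z-u'+i\theta_v}\,du' .
\]
By the Plemelj formula, the function
\[
\Psi(z)=\begin{cases}\Psi_{N^+}(z)&\text{on the lower half of }\mathbb D,\\[2pt]\Psi_{N^+}(z)+r\,e^{T\alpha_v(z+i\theta_v)}\,\Psi_N(z+2i\theta_v)&\text{on the upper half}\end{cases}
\]
is holomorphic on $\mathbb D$.

Let $\varphi(z)$ be the integral $\int_0^z\omega_{0,1}$ for the curve $\lambda$, continued analytically from the lower half to all of $\mathbb D$. By the reflection principle applied to $H-\phi_v$,
\[
\re\varphi(z)=\begin{cases}\frac12H(\bar z)&\text{on the lower half},\\[2pt]\phi_v(u)-\frac12H(z+2i\theta_v)&\text{on the upper half}.\end{cases}
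\]
Let $\epsilon$ be the distance from $z$ to the horizontal diameter. On the upper half, $\frac12H(\bar z)\le\re\varphi(z)-c\epsilon$, because $H$ is concave in $\theta$ and $\mu_v>0$.

Put $r'=re^{-T\xi_v(\lambda)}$. Proposition \ref{prop:bounds} now gives
\[
|\Psi e^{-T\varphi}|\le T^C(1+r')/\epsilon\qquad\text{on }\mathbb D .
\]
A holomorphic function with this bound is $O(T^C(1+r'))$ on smaller discs. To see this, multiply it by a quadratic polynomial vanishing at the ends of the diameter and apply the maximum principle.

In the lower half, away from the diameter, Lemma \ref{lem:wave} expands $\Psi e^{-T\varphi}$ in powers of $1/T$. The coefficients continue holomorphically to $\mathbb D$. This continuation corresponds to a path $\gamma$ that crosses the oval and ends at the point $z+2i\theta_v$ of $\Sigma_+$. By the three circles theorem, the expansion remains valid at a fixed point $z$ of the upper half, with an error $O((1+r')T^{-m})$ for every $m$.

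At this point $\Psi_{N^+}e^{-T\varphi}$ is exponentially small. The other term is given by Lemma \ref{lem:wave}, with a path that stays in the cut cylinder. That path is $\gamma+\mathcal B_v$, up to $\mathcal A$-cycles, which do not affect the absolute values. After the exponential factors are removed, both expansions have a leading coefficient bounded away from $0$ and $\infty$. Comparing absolute values, we obtain
\begin{multline}\label{eq:match}
-\log r'\sim\re\Big(\mathcal L_\lambda(\gamma+\mathcal B_v)-T\int_{\gamma+\mathcal B_v}\omega_{0,1}\Big)\\
-\re\Big(\mathcal L_{\lambda+e_v/T}(\gamma)-T\int_\gamma\omega_{0,1}\Big),
\end{multline}
where $\omega_{0,1}$ refers to the curve $\lambda$ in both brackets.

We expand the second bracket around $\lambda$ with \eqref{eq:variation}. In the first we use the quasi-periodicity of the prime form \cite{Fay},
\[
\mathcal E(\gamma+\mathcal B_v)=\pm\,\mathcal E(\gamma)\exp\Big(-\int_\gamma\oint_{\mathcal B_v}B-\frac12\oint_{\mathcal B_v}\oint_{\mathcal B_v}B\Big).
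\]
All the terms of \eqref{eq:match} that involve $\gamma$ cancel. What remains is
\begin{multline*}
\log\frac{Z(N+e_v)}{Z(N)}\sim-T\xi_v(\lambda)+\frac12\re\oint_{\mathcal B_v}\oint_{\mathcal B_v}B\\
+\sum_{\substack{n\ge1\\2g-2+n>0}}\frac{T^{2-2g-n}}{n!}\oint_{\mathcal B_v}\!\cdots\!\oint_{\mathcal B_v}\omega_{g,n}.
\end{multline*}
By \eqref{eq:variation} and the definition of $F_0$, the right-hand side is the Taylor expansion of
\[
\sum_{g\ge0}T^{2-2g}\big(F_g(\lambda+e_v/T)-F_g(\lambda)\big).
\]

\subsection{Conclusion}
We may enlarge $\mathcal K$ to a product of intervals. Any two integer points of $T\mathcal K$ are then joined by a lattice path of $O(T)$ steps inside $T\mathcal K$. The last expansion holds at each step with a uniform error $O(T^{-m})$, for every $m$. Summing along the path proves Theorem \ref{thm:main}.

For Corollary \ref{cor:theta}, write $\Xi(\kappa)=\sum_kZ(N+k)\kappa^{N+k}$. By \eqref{eq:count} and \eqref{eq:Nmoments}, the terms with $|k|>\sqrt T$ contribute $O(T^{-m})\,\Xi(|\kappa|)$ for every $m$. To the other terms we apply Theorem \ref{thm:main}. Since $\nabla F_0=-\xi$ and the Hessian of $F_0$ is negative definite, they are bounded by $Ce^{-c|k|^2}Z(N)|\kappa^N|$. Hence the errors are summable and $\Xi(|\kappa|)\le CZ(N)|\kappa^N|$, which proves the corollary. \qed

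\begin{thebibliography}{99}

\bibitem{ABDKS} A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian and S. Shadrin, \emph{KP integrability of non-perturbative differentials}, arXiv:2412.18592.

\bibitem{BBE} M. Berg\`ere, G. Borot and B. Eynard, \emph{Rational differential systems, loop equation, and application to the $q$th reductions of KP}, Ann. Henri Poincar\'e 16 (2015).

\bibitem{BE} M. Berg\`ere and B. Eynard, \emph{Determinantal formulae and loop equations}, arXiv:0901.3273.

\bibitem{BEO} G. Borot, B. Eynard and N. Orantin, \emph{Abstract loop equations, topological recursion and new applications}, Commun. Number Theory Phys. 9 (2015).

\bibitem{BG} G. Borot and A. Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models in the one-cut regime}, Comm. Math. Phys. 317 (2013).

\bibitem{BGK} G. Borot, A. Guionnet and K. Kozlowski, \emph{Large-$N$ asymptotic expansion for mean field models with Coulomb gas interaction}, Int. Math. Res. Not. (2015).

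\bibitem{BKMP} V. Bouchard, A. Klemm, M. Mari\~no and S. Pasquetti, \emph{Remodeling the B-model}, Comm. Math. Phys. 287 (2009).

\bibitem{Br} A. Brini, \emph{Conifold gap and all genus mirror symmetry for local $\PP^2$}, preprint (2025).

\bibitem{CGM} S. Codesido, A. Grassi and M. Mari\~no, \emph{Spectral theory and mirror curves of higher genus}, Ann. Henri Poincar\'e 18 (2017).

\bibitem{EM} B. Eynard and M. Mari\~no, \emph{A holomorphic and background independent partition function for matrix models and topological strings}, J. Geom. Phys. 61 (2011).

\bibitem{EO} B. Eynard and N. Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).

\bibitem{EO2} B. Eynard and N. Orantin, \emph{Computation of open Gromov--Witten invariants for toric Calabi--Yau 3-folds by topological recursion, a proof of the BKMP conjecture}, Comm. Math. Phys. 337 (2015).

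\bibitem{FCCZ} B. Fang, J. Chen, L. Chen and Z. Zong, \emph{Conifold gap theorem for topological recursion}, arXiv:2608.11960.

\bibitem{FLZ} B. Fang, C.-C. M. Liu and Z. Zong, \emph{On the remodeling conjecture for toric Calabi--Yau 3-orbifolds}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Fay} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer (1973).

\bibitem{FIK} A. Fokas, A. Its and A. Kitaev, \emph{The isomonodromy approach to matrix models in 2D quantum gravity}, Comm. Math. Phys. 147 (1992).

\bibitem{GHM} A. Grassi, Y. Hatsuda and M. Mari\~no, \emph{Topological strings from quantum mechanics}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{Gu} L. Gurvits, \emph{On multivariate Newton-like inequalities}, in Advances in Combinatorial Mathematics, Springer (2009).

\bibitem{GL} L. Gurvits and J. Leake, \emph{Counting matchings via capacity-preserving operators}, Combin. Probab. Comput. 30 (2021).

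\bibitem{IM} K. Iwaki and O. Marchal, \emph{Painlev\'e 2 equation with arbitrary monodromy parameter, topological recursion and determinantal formulas}, Ann. Henri Poincar\'e 18 (2017).

\bibitem{KM} R. Kashaev and M. Mari\~no, \emph{Operators from mirror curves and the quantum dilogarithm}, Comm. Math. Phys. 346 (2016).

\bibitem{KMZ} R. Kashaev, M. Mari\~no and S. Zakany, \emph{Matrix models from operators and topological strings, 2}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{KO} R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).

\bibitem{KO2} R. Kenyon and A. Okounkov, \emph{Limit shapes and the complex Burgers equation}, Acta Math. 199 (2007).

\bibitem{MZ} M. Mari\~no and S. Zakany, \emph{Matrix models from operators and topological strings}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{Mi} G. Mikhalkin, \emph{Real algebraic curves, the moment map and amoebas}, Ann. of Math. 151 (2000).

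\bibitem{MR} G. Mikhalkin and H. Rullg{\aa}rd, \emph{Amoebas of maximal area}, Int. Math. Res. Not. (2001).

\bibitem{Ol} J. A. Olarte, \emph{The moduli space of Harnack curves in toric surfaces}, Forum Math. Sigma 9 (2021).

\bibitem{PR} M. Passare and H. Rullg{\aa}rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004).

\bibitem{So} A. Soshnikov, \emph{Determinantal random point fields}, Russian Math. Surveys 55 (2000).

\bibitem{Th} E. Thoma, \emph{A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits}, preprint (2025).

\bibitem{Za} S. Zakany, \emph{Matrix models for topological strings: exact results in the planar limit}, preprint (2018).

\end{thebibliography}

\end{document}
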